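\documentclass[12pt]{amsart}
\usepackage[mathcal]{eucal}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}_p}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Tc}{\T_{\mathrm c}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ch}{\operatorname{ch}}
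\newcommand{\Tr}{\operatorname{Trace}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}

\title{The Chern character of the Kashaev bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The local representations of the quantum Teichm\"uller space at an $N$--th root of unity form a projective bundle over the moduli space of a punctured surface, called the Kashaev bundle. We compute all of its rational characteristic classes, for every surface and every $N$. They are explicit polynomials in the even Miller--Morita--Mumford classes. As a consequence, in genus at least $7$ the bundle has no flat connection over any finite cover of the moduli space. The proof compares the bundle with a direct image under the Frobenius map in positive characteristic. The same comparison gives a closed formula for the traces of periodic diffeomorphisms of order prime to $N$. It also shows that the Bonahon--Liu traces of any pseudo-Anosov diffeomorphism are non-zero when $N$ is a power of a large prime.
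\end{abstract}

\maketitle

A quantization of a character variety of a surface $S$ usually produces a family of projective spaces parametrized by the Teichm\"uller space of $S$. For a compact gauge group, this family has a flat connection \cite{Hit}, and the monodromy gives the quantum representations of the mapping class group. Its Chern character is known, even over the compactified moduli space \cite{MOPPZ}.

The quantum Teichm\"uller space of Chekhov--Fock \cite{CF} and Kashaev \cite{Kash} is the hyperbolic counterpart of this theory. Let $S$ be an oriented surface of genus $g$ with $s\geq1$ punctures and $\chi(S)<0$, and let $\Gamma$ be its mapping class group. Let $q^2$ be a primitive $N$--th root of unity, with $q^N=(-1)^{N+1}$. Following a suggestion of Kashaev, Bai, Bonahon and Liu \cite{BBL} assembled the local representations of the quantum Teichm\"uller space into a $\Gamma$--equivariant bundle of projective spaces over the cusped Teichm\"uller space $\Tc(S)$. This is the \emph{Kashaev bundle} $\K$. Its fibers come from vector spaces of dimension $N^m$, where $m=-2\chi(S)$. A diffeomorphism acts on the fiber over each of its fixed points, and this action is closely related to the quantum hyperbolic invariants of its mapping torus \cite{BasBen, GarYu2}. We take the central load equal to $1$ throughout. Mazzoli \cite{Maz} found a finite ambiguity in the transition functions of \cite{BBL}; the construction in \S\ref{sect:Bundle} makes a canonical choice.

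The transition functions of $\K$ vary with the hyperbolic metric. For this reason, the theory yields representations of a groupoid and of the stabilizers of points \cite{BonLiu, BBL, Ish}, but not of $\Gamma$. One would like to know which bundle over the moduli space has been constructed, and whether a flat connection could remove the dependence on the metric. This paper answers the first question rationally, and the second one negatively.

A projective bundle has a Chern character, equal to $\ch(V)\,\E^{-c_1(V)/\operatorname{rank}V}$ when the bundle is the projectivization of a vector bundle $V$. It determines all rational characteristic classes. Let $\kappa_j\in H^{2j}(\Gamma;\Q)$ be the Miller--Morita--Mumford classes, in the normalization of Arbarello and Cornalba \cite{ArbCor}, and let $B_j$ be the Bernoulli numbers. Our main result is proved in \S\ref{sect:Chern}.

\begin{thm}
\label{thm:Main}
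For every $S$, $N$ and $q$ as above, the following holds in $H^*(\Gamma;\Q)$:
$$
\ch(\K)=N^m\exp\Bigl(\,\sum_{j\geq1}\frac{B_{2j}}{2j\,(2j)!}\Bigl(1-\frac1{N^{2j}}\Bigr)\kappa_{2j}\Bigr).
$$
\end{thm}

The first term in the exponential is $\frac1{24}(1-N^{-2})\,\kappa_2$. For any single $N\geq2$, the Kashaev bundle therefore determines all the even classes $\kappa_{2j}$. In this sense it complements the Hodge bundle, whose Chern character involves only the odd ones \cite{Mum}.

\begin{cor}
\label{cor:NotFlat}
Suppose that $N\geq2$ and that $\kappa_2\neq0$, which holds if $g\geq7$. Then $\K$ has no flat projective connection invariant under a finite index subgroup of $\Gamma$. In particular, it is non-trivial over every finite cover of the moduli space, and is not induced by a projective representation of such a subgroup.
\end{cor}

The non-triviality of $\K$ is announced at the end of \cite{BBL}, through an obstruction to lifting it to a vector bundle. To our knowledge the proof has not appeared. For continuous lifts, the obstruction is a torsion class in $H^3(\Gamma;\Z)$. It vanishes on the pure mapping class group when $g\geq4$, since the second homology of that group is free \cite{KorSti}. The classes of Theorem~\ref{thm:Main} are of a different nature, and start in degree $4$.

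The proof never writes down an intertwining operator. The bundle of endomorphism algebras of $\K$ is defined over the ring of cyclotomic integers. Modulo a prime $p$ dividing $N$, it is the direct image under the Frobenius map of the corresponding bundle for $N/p$. The Chern character of such a direct image is easy to compute. The difficulty is to return to characteristic $0$, because $p$ is prescribed and the varieties involved are not proper. This is where locality is used: the Kashaev bundle is assembled from polygons, and the configuration space of a polygon has good reduction at every prime.

Two of the ingredients come from other contexts. Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR} used Frobenius direct images to compute the classes of splitting bundles of Azumaya algebras, for Lie algebras in characteristic $p$. The computation of the Chern character of a Frobenius direct image follows Pink and R\"ossler \cite{PinRos}.

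In \S\ref{sect:Invariants}, we apply the same reduction to the fiber over a fixed point of a diffeomorphism $\phi$. Let $L_\phi$ be a matrix representing the action of $\phi$ on this fiber, with $|\det L_\phi|=1$.

\begin{thm}
\label{thm:Periodic}
Let $\phi$ be periodic of order $n$ prime to $N$, and let $NN^*\equiv1$ modulo $n$. Suppose that the quotient surface $O=S/\phi$ has $c$ branch points, of orders $d_1$, \dots, $d_c$. Let $\theta_i$ be the rotation angle of $\phi^{n/d_i}$ above the $i$--th one. Then, at every fixed point of $\phi$ in $\Tc(S)$,
$$
|\Tr L_\phi|=N^{c-2\chi(O)}\prod_{i=1}^c\left|\frac{\sin(N^*\theta_i/2)}{\sin(\theta_i/2)}\right|,
$$
where $\chi(O)$ is the Euler characteristic of the underlying punctured surface.
\end{thm}

For a pseudo-Anosov diffeomorphism, the fixed point of interest comes from the hyperbolic metric of the mapping torus. Here we use the irreducible representations of Bonahon and Liu \cite{BonLiu}, whose traces are the subject of the volume conjecture of Bonahon, Wong and Yang \cite{BWY}.

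\begin{thm}
\label{thm:PA}
Let $\phi$ be pseudo-Anosov. For all but finitely many primes $p$, for every power $N$ of $p$ and for every choice of $\phi$--invariant puncture weights, the Bonahon--Liu intertwiner of $\phi$ at the hyperbolic character has non-zero trace.
\end{thm}

This follows from a congruence with $\det(\Id-d\phi)$, given in Proposition~\ref{prop:Congruence}. Congruences of a similar kind appear in \cite{GSWZ} for the perturbative invariants of cusped $3$--manifolds. Garoufalidis and Yu \cite{GarYu1} conjecture that the leading terms of those invariants are given by these traces, and prove this for the one-puncture torus. Our methods do not give the exponential growth rate predicted by the volume conjecture.

\section{The Chekhov-Fock algebra of a polygon}
\label{sect:Polygon}

\subsection{Coefficients}

An element $q$ of a commutative ring $R$ is \emph{$N$--admissible} if it is a root of the cyclotomic polynomial of order $N$ when $N$ is odd, and of order $2N$ when $N$ is even. For $R=\C$, this is the hypothesis of the introduction. The universal example is a ring of cyclotomic integers, which embeds in $\C$. It follows that every $N$--admissible $q$ satisfies $q^{2N}=q^{N^2}=1$ and
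\begin{equation}
\label{eq:Product}
\prod_{j=0}^{N-1}\bigl(1+q^{2j+1}X\bigr)=1+X^N.
\end{equation}

\subsection{Triangulated polygons}

Let $\lambda$ be an ideal triangulation of a surface, possibly with boundary. Its Chekhov-Fock algebra $\T_\lambda^q$ over $R$ has a basis of Weyl ordered monomials $X^\gamma$, where $\gamma$ assigns an integer to each edge. The product is
$$
X^\gamma X^\delta=q^{\sigma(\gamma,\delta)}X^{\gamma+\delta},
$$
where $\sigma$ is the skew-symmetric form of \cite[\S1]{BBL}. We write $X_i=X^{e_i}$ for the generator of the $i$--th edge. The element $H=X^{(1,\dots,1)}$ is central.

Now let $\lambda$ triangulate a polygon $P$ with $d\geq3$ sides. Set $\A_\lambda^q=\T_\lambda^q/(H-1)$. Its monomials are indexed by the lattice $\Lambda_\lambda=\Z^{2d-3}/\Z(1,\dots,1)$, of rank $2(d-2)$.

\begin{lem}
\label{lem:Cut}
Cut $P$ along some diagonals of $\lambda$ into triangulated polygons $(P_i,\lambda_i)$. The fusion embedding $\T_\lambda^q\to\bigotimes_i\T_{\lambda_i}^q$ induces an isomorphism $\A_\lambda^q\cong\bigotimes_i\A_{\lambda_i}^q$.
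\end{lem}

\begin{proof}
The embedding copies the exponent of each cut diagonal onto its two sides. An element of $\bigoplus_i\Lambda_{\lambda_i}$ is a system of exponents on the pieces, given up to a constant on each piece. The pieces are glued along a tree. We can therefore choose the constants so that the exponents match along each cut, and this choice is unique up to a global constant.
\end{proof}

Let $T_\lambda$ be the split torus over $\Z$ with characters $x^\gamma$, $\gamma\in\Lambda_\lambda$. A point of $T_\lambda$ is a system of edge weights $x_i$ with product $1$. The map $x^\gamma\mapsto X^{N\gamma}$ embeds the coordinate ring $R[T_\lambda]$ in the center of $\A_\lambda^q$. Over this subring, $\A_\lambda^q$ is free of rank $N^{2(d-2)}$.

Given $d$ distinct points of the projective line, indexed by the vertices of $P$, give each diagonal of $\lambda$ its usual shear weight. This is minus the cross-ratio of the four surrounding vertices. Conversely, invertible weights on the diagonals determine a configuration of $d$ points up to $\PGL_2$, one triangle at a time. Thus the moduli scheme $M_{0,d}$ of configurations of distinct points is an open subscheme of the torus of diagonal weights, over $\Z$. Let $Y(P)\subset T_\lambda$ be its preimage. Using the relation $\prod x_i=1$ to eliminate one side weight, we obtain
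\begin{equation}
\label{eq:Y}
Y(P)\cong M_{0,d}\times\Gm^{d-1}.
\end{equation}
Let $\A_N^q(P)$ be the restriction of $\A_\lambda^q$ to $Y(P)_R$, considered as a bundle of algebras.

\subsection{Diagonal exchanges}

Let $\lambda'$ be obtained from $\lambda$ by exchanging the diagonal $1$ of a square with sides $2$, $3$, $4$, $5$, indexed as in \cite[\S4.1]{BBL}. The Chekhov-Fock coordinate change is given by
\begin{equation}
\label{eq:Flip}
\begin{aligned}
X_1'&=X_1^{-1},\\
X_i'&=(1+qX_1)X_i=X^{e_i}+X^{e_i+e_1}&&\text{for }i=2,4,\\
X_i'^{-1}&=X_i^{-1}(1+qX_1^{-1})=X^{-e_i}+X^{-e_i-e_1}&&\text{for }i=3,5,
\end{aligned}
\end{equation}
and fixes the other generators. We use the following facts over $\C$, from \cite{CF, Liu} and \cite[\S4.1]{BBL}. These formulas define isomorphisms of fraction algebras, and preserve $H$. Their composition along a sequence of exchanges depends only on the first and last triangulations. They commute with diffeomorphisms and with fusion embeddings.

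\begin{prop}
\label{prop:Polygon}
Let $q\in R$ be $N$--admissible. The coordinate changes identify the pairs $\bigl(Y(P),\A_N^q(P)\bigr)$ defined by the different triangulations of $P$, in a transitive way. If $P$ is cut into polygons $P_i$, then $Y(P)$ is an open subscheme of $\prod_iY(P_i)$, and $\A_N^q(P)$ is the restriction of the tensor product of the $\A_N^q(P_i)$.
\end{prop}

\begin{proof}
By \eqref{eq:Product}, the $N$--th powers of the formulas \eqref{eq:Flip} are
$$
x_1'=x_1^{-1},\qquad x_i'=(1+x_1)x_i,\qquad x_i'=(1+x_1^{-1})^{-1}x_i.
$$
On the diagonals, these are the transformation rules for the shear weights of one configuration. Both $x_1$ and $1+x_1$ are units on $M_{0,d}$. The formulas therefore identify the two versions of $Y(P)$.

By \eqref{eq:Product} again, $1+qX_1^{\pm1}$ divides the central unit $1+x_1^{\pm1}$, so it is invertible in $\A_N^q(P)$. Hence \eqref{eq:Flip} makes sense in this algebra. What remains to be checked is a list of identities between its elements: the commutation relations, the compatibility with composition, and the compatibility with Lemma~\ref{lem:Cut}. They hold over $\C$. They hold over the cyclotomic integers because the algebra is torsion free there, and over $R$ by base change.
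\end{proof}

\section{The Kashaev bundle}
\label{sect:Bundle}

\subsection{Weight systems}

An \emph{ideal cell decomposition} $\mu$ of $S$ is an isotopy class of systems of disjoint arcs joining punctures, which cut $S$ into polygons with at least three sides. These form a poset $\D$ under inclusion. Its geometric realization $|\D|$ is contractible, and $\Gamma$ acts on $\D$ with finitely many orbits and finite stabilizers \cite{Har, Pen}.

For $\mu\in\D$, let $Y_\mu$ be the product of the $Y(P)$ over the polygons of $\mu$. It is smooth over $\Z$, of relative dimension $2m$. Let $\A_N^q$ denote the tensor product of the $\A_N^q(P)$. If $\mu\subset\mu'$, Proposition~\ref{prop:Polygon} gives an open immersion $Y_\mu\to Y_{\mu'}$ that identifies the bundles $\A_N^q$. A mapping class $\phi$ similarly gives an isomorphism $Y_\mu\to Y_{\phi(\mu)}$. All these maps also identify the cotangent bundles $\Omega$.

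When $\mu$ is a triangulation, $\A_N^q$ is the tensor product of $m$ triangle algebras, each with $H=1$. This is Kashaev's algebra \cite{Kash, GuoLiu}. Over $\C$, each of its fibers has dimension $N^{2m}$ and has an irreducible module $V=V_1\otimes\dots\otimes V_m$ of dimension $N^m$ \cite[\S2]{BBL}. The fiber is therefore $\End(V)$, and $\A_N^q$ is an Azumaya algebra. The restriction of $V$ to the Chekhov-Fock algebra of $S$ is a local representation in the sense of \cite{BBL}.

\begin{defi}
A \emph{weight system} $x$ is a family of points $x_\mu\in Y_\mu(\C)$, compatible with the inclusions in $\D$.
\end{defi}

Since $|\D|$ is simply connected, the fibers of $\A_N^q$ at the points $x_\mu$ are canonically identified to a single matrix algebra. Let $\K_x$ be the projective space of its irreducible module. The $\K_x$ form a $\Gamma$--equivariant projective bundle $\K$ over the space of weight systems.

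\subsection{Positive weights}
\label{subsect:Positive}

Positive shear weights define configurations of distinct points, and the coordinate changes preserve positivity. The positive weight systems therefore form a manifold $\W^+\cong\R^{2m}$. For a given triangulation, a point of $\W^+$ is a positive weight on each side of each triangle, with product $1$ on each triangle.

Give each edge $e$ of $S$ the product $x_e$ of the weights of its two sides. By compatibility with fusion, the $x_e$ transform as shear coordinates. In logarithmic coordinates this map is linear. Its image is the hyperplane $\sum_e\log x_e=0$. Its kernel is the space of real $1$--cycles of the dual graph, namely $H_1(S;\R)$.

Let $l_v$ be the sum of the $\log x_e$ around the puncture $v$. The $l_v$ do not depend on the triangulation, and they define a submersion from $\W^+$ to the hyperplane $\sum_vl_v=0$ of $\R^s$. Its zero set $\W_0^+$ is the preimage of the cusped Teichm\"uller space, and $\W_0^+\to\Tc(S)$ is a bundle of affine spaces.

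Over $\W^+$, trivialize $\A_N^q$ by the elements $W^\gamma=(x^\gamma)^{-1/N}X^\gamma$, using positive roots. Then \eqref{eq:Flip} becomes
$$
W_2'=(1+x_1)^{-1/N}\bigl(1+q\,x_1^{1/N}W_1\bigr)W_2,
$$
with similar formulas for the other edges. The only weight that occurs is the shear coordinate $x_1$ of the exchanged diagonal. Consequently, $\K$ descends from $\W_0^+$ to $\Tc(S)$. The transition function of a diagonal exchange is the intertwiner of the square, tensored with the identity on the other triangles. This is the Kashaev bundle of \cite{BBL} for central load $1$, with one definite choice among the intertwiners of \cite{Maz}.

The spaces $\W^+$, $\W_0^+$ and $\Tc(S)$ are contractible. Their $\Gamma$--equivariant cohomology is therefore $H^*(\Gamma;\Q)$, and we may compute on any of them.

\subsection{The Chern character of a projective bundle}
\label{subsect:Projective}

Let $\A$ be an Azumaya algebra of rank $r^2$, with associated projective bundle $\mathcal P$. The representation $(\C^r)^{\otimes r}\otimes\det^{-1}$ of $\PGL_r$ defines a vector bundle $E$. We set
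$$
\ch(\mathcal P)=r\,\bigl(r^{-r}\ch(E)\bigr)^{1/r}.
$$
When $\A=\End(V)$, this is $\ch(V)\E^{-c_1(V)/r}$. Let $c\mapsto c^\vee$ multiply classes of degree $2j$ by $(-1)^j$. We have $E\otimes E^*\cong\A^{\otimes r}$, and passing to the opposite algebra replaces $E$ by $E^*$. Hence
\begin{equation}
\label{eq:Dual}
\ch(\mathcal P)\ch(\mathcal P)^\vee=\ch(\A),\qquad \ch(\mathcal P^{\mathrm{op}})=\ch(\mathcal P)^\vee.
\end{equation}
The definition and these identities apply equally in singular and in \'etale cohomology.

\section{The Frobenius map}
\label{sect:Frobenius}

In this section $k=\Fbar$, $N=pM$, and $q\in k$ is $N$--admissible. Then $q^p$ is $M$--admissible. Indeed, this already holds over the cyclotomic integers, except for a sign when $p=2$. Since cyclotomic polynomials have coefficients in $\F_p$, the element $q$ is $M$--admissible as well.

Let $F$ be the absolute Frobenius map of $Y_{\mu,k}$. It is finite and flat, and it commutes with open immersions. For a vector bundle $E$, the direct image $F_*E$ is the same sheaf, on which a function $f$ acts through $f^p$.

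\begin{lem}
\label{lem:Frobenius}
There are isomorphisms $\A_N^q\cong F_*\A_M^{q^p}$ of vector bundles on the $Y_{\mu,k}$, compatible with inclusions of cell decompositions and with $\Gamma$.
\end{lem}

\begin{proof}
Choose a triangulation containing $\mu$. The map $\sum a_\gamma X^\gamma\mapsto\sum a_\gamma^pX^\gamma$ is a ring isomorphism from the algebra with parameter $q$ to the one with parameter $q^p$. A function $f=\sum a_\gamma x^\gamma$ acts on $\A_N^q$ through $\sum a_\gamma X^{N\gamma}$. The image of this element is
$$
\sum a_\gamma^pX^{pM\gamma}=\Bigl(\sum a_\gamma X^{M\gamma}\Bigr)^p,
$$
which is the action of $f^p$ on $\A_M^{q^p}$. This gives the isomorphism. It commutes with \eqref{eq:Flip}, because all the coefficients there are $1$ in the basis of Weyl ordered monomials.
\end{proof}

For a vector space or vector bundle $U$ in characteristic $p$, let $\Sym^{<p}U$ be the quotient of the symmetric algebra of $U$ by the ideal generated by $p$--th powers of elements of $U$. If $U$ is filtered by lines $L_i$, then $\Sym^{<p}U$ is filtered by the lines $\bigotimes_iL_i^{k_i}$ with $0\leq k_i<p$. The next lemma is standard; see \cite{PinRos}.

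\begin{lem}
\label{lem:Filtration}
For a vector bundle $E$ on $Y_{\mu,k}$, the bundle $F^*F_*E$ has a canonical filtration with associated graded bundle $E\otimes\Sym^{<p}\Omega$.
\end{lem}

\begin{proof}
We have $F^*F_*E=\OO\otimes_{\OO^p}E$. Filter it by the powers of the kernel $I$ of the multiplication $\OO\otimes_{\OO^p}\OO\to\OO$. In coordinates $x_i$ on the torus, this algebra is $\OO[u_1,\dots,u_{2m}]/(u_i^p)$, with $u_i=1\otimes x_i-x_i\otimes1$. The ideal $I$ is generated by the $u_i$, and $I/I^2=\Omega$.
\end{proof}

\section{The Chern character}
\label{sect:Chern}

\subsection{A simplicial scheme}

Consider the category whose objects are the ideal cell decompositions, and where a morphism $\mu\to\mu'$ is a mapping class $\phi$ with $\phi(\mu)\subset\mu'$. Keep one object in each orbit, so that the category is finite. The functor $\mu\mapsto Y_\mu$ defines a simplicial scheme $Y_\bullet$ over $\Z$, with
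$$
Y_n=\bigsqcup_{\mu_0\to\dots\to\mu_n}Y_{\mu_0}.
$$
The bundles $\Omega$ and $\A_N^q$ are vector bundles on $Y_{\bullet,R}$. The constructions of \S\ref{sect:Frobenius} apply to $Y_{\bullet,k}$, since the structure maps are open immersions on each component.

Fix a prime $\ell$ not dividing $N$. When $\ell$ is invertible in $R$, a vector bundle on $Y_{\bullet,R}$ has a Chern character with components in the \'etale cohomology groups $H^{2j}(Y_{\bullet,R},\Q_\ell(j))$. It is functorial, additive and multiplicative, and it obeys the splitting principle. Over $\C$, it agrees with the topological Chern character under the comparison isomorphism. See \cite{Gro, Gil}.

A place $\pp$ of $\Qbar$ above $p$ has a valuation ring $R_\pp\subset\Qbar$, with residue field $\Fbar$.

\begin{lem}
\label{lem:Specialization}
If $p\neq\ell$, the restriction maps from the $\ell$--adic cohomology of $Y_{\bullet,R_\pp}$ to those of $Y_{\bullet,\Qbar}$ and $Y_{\bullet,\Fbar}$ are isomorphisms.
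\end{lem}

\begin{proof}
We use the following form of smooth and proper base change. Let $f$ be the structure map of the complement of a relative normal crossing divisor in a smooth proper scheme over $\Z[1/\ell]$. Then the sheaves $R^if_*(\Z/\ell^r)$ are locally constant, and their formation commutes with base change \cite[Th.~finitude, Appendice]{SGA}.

The scheme $M_{0,d}$ has such a compactification over $\Z$, namely $\overline M_{0,d}$ \cite{Knu}. By \eqref{eq:Y}, so does every $Y_\mu$. Since $R_\pp$ is strictly henselian, the assertion holds for each $Y_n$ with finite coefficients. The spectral sequence of the simplicial scheme gives it for $Y_\bullet$, and we pass to the limit in $r$.
\end{proof}

\subsection{The bundle of algebras}

Let $y_1$, \dots, $y_{2m}$ be the Chern roots of $\Omega$, and set
$$
\Theta_N=\prod_{i=1}^{2m}\frac{\E^{y_i}-1}{\E^{y_i/N}-1}.
$$

\begin{prop}
\label{prop:Algebra}
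Let $k$ be $\Qbar$, or $\Fbar$ with $p\neq\ell$. For every $N$--admissible $q\in k$, we have $\ch(\A_N^q)=\Theta_N$ in the cohomology of $Y_{\bullet,k}$.
\end{prop}

\begin{proof}
Every $N$--admissible element of $\Qbar$ lies in $R_\pp$, and every $N$--admissible element of $\Fbar$ is the reduction of such an element. Both sides of the formula are then defined over $R_\pp$. By Lemma~\ref{lem:Specialization}, the statement for a given $N$ holds over all the fields $k$ as soon as it holds over one of them.

We argue by induction on $N$, among the integers prime to $\ell$. For $N=1$, the bundle is the trivial line bundle. Otherwise write $N=pM$ with $p$ prime, and work over $\Fbar$.

Let $\psi^p$ be the ring automorphism that multiplies classes of degree $2j$ by $p^j$. Since $F^*L=L^{\otimes p}$ for a line bundle $L$, the splitting principle gives $\ch(F^*E)=\psi^p\ch(E)$ for every $E$. Lemmas~\ref{lem:Frobenius} and \ref{lem:Filtration} and the induction hypothesis now give
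\begin{align*}
\psi^p\ch(\A_N^q)&=\ch\bigl(F^*F_*\A_M^{q^p}\bigr)=\ch\bigl(\A_M^{q^p}\bigr)\,\ch\bigl(\Sym^{<p}\Omega\bigr)\\
&=\prod_i\frac{\E^{y_i}-1}{\E^{y_i/M}-1}\ \prod_i\frac{\E^{py_i}-1}{\E^{y_i}-1}=\psi^p\,\Theta_N.\qedhere
\end{align*}
\end{proof}

\subsection{The projective bundle}

For an $N$--admissible $q\in\Qbar$, let $\mathcal P^q$ be the projective bundle of the Azumaya algebra $\A_N^q$ on $Y_{\bullet,\Qbar}$. By \eqref{eq:Dual}, Proposition~\ref{prop:Algebra} computes the product $\ch(\mathcal P^q)\ch(\mathcal P^q)^\vee$. We now show that the two factors are equal.

\begin{lem}
\label{lem:Galois}
The class $\ch(\mathcal P^q)$ is the same for all $N$--admissible $q\in\Qbar$, and it is equal to $\ch(\mathcal P^q)^\vee$.
\end{lem}

\begin{proof}
By \eqref{eq:Y}, each $Y_\mu$ is the complement of a hyperplane arrangement defined over $\Q$. Its cohomology ring is generated by the classes of degree $1$ attached to the equations of the hyperplanes \cite{Bri}. The Galois group $G$ of $\Qbar$ over $\Q$ therefore acts on $H^i(Y_{\mu,\Qbar},\Q_\ell)$ by a power of the cyclotomic character. By the spectral sequence, every composition factor of $H^{2j}(Y_{\bullet,\Qbar},\Q_\ell(j))$ is such a power.

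The group $G$ permutes the finitely many $q$ transitively, and it permutes the classes $\ch_j(\mathcal P^q)$ accordingly. So it acts on their span through a finite quotient, and this representation is semisimple. The only power of the cyclotomic character with finite image is the trivial one. Hence $G$ fixes these classes, and they are all equal.

Finally, $X^\gamma\mapsto X^\gamma$ defines an isomorphism from $\A_N^{q^{-1}}$ to the opposite of $\A_N^q$. It commutes with \eqref{eq:Flip}, as the expressions in Weyl ordered monomials show. By \eqref{eq:Dual}, it follows that $\ch(\mathcal P^q)^\vee=\ch(\mathcal P^{q^{-1}})=\ch(\mathcal P^q)$.
\end{proof}

\begin{thm}
\label{thm:General}
Let $B$ be a manifold with an action of $\Gamma$ and a continuous equivariant family of weight systems. Then $\ch(\K)^2=\Theta_N$ in the equivariant cohomology $H^*_\Gamma(B;\Q)$.
\end{thm}

\begin{proof}
Proposition~\ref{prop:Algebra}, Lemma~\ref{lem:Galois} and \eqref{eq:Dual} give $\ch(\mathcal P^q)^2=\Theta_N$ on $Y_{\bullet,\Qbar}$. By the comparison isomorphism, the same identity holds in the rational cohomology of the geometric realization of $Y_\bullet(\C)$.

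Replace each $Y_{\mu_0}(\C)$ by a copy of $B$. This gives a simplicial space that maps to $Y_\bullet(\C)$. Its realization is homotopy equivalent to the homotopy quotient of $|\D|\times B$ by $\Gamma$. As $|\D|$ is contractible, this is the homotopy quotient of $B$. The bundle $\mathcal P^q$ pulls back to $\K$, and the identity pulls back as well.
\end{proof}

\subsection{The moduli space}

It remains to find the Chern roots of $\Omega$ over the Teichm\"uller space.

\begin{lem}
\label{lem:Tangent}
In $H_\Gamma^*(\W_0^+;\Q)$ and for $j\geq1$, the power sum $\sum_iy_i^j$ is equal to $2\kappa_j$ if $j$ is even, and to $0$ if $j$ is odd.
\end{lem}

\begin{proof}
Over $\W^+$, the bundle $\Omega$ is the complexification of the real cotangent bundle. By \S\ref{subsect:Positive}, the tangent bundle of $\W^+$ along $\W_0^+$ has an equivariant filtration with three quotients. They are the vertical bundle of $\W_0^+\to\Tc(S)$, the tangent bundle of $\Tc(S)$, and the bundle with fiber $\{\sum_vl_v=0\}\subset\R^s$.

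The third quotient is flat. So is the first: in logarithmic coordinates, a diagonal exchange is a fixed linear map plus functions of $x_1$, and $x_1$ is constant on the fibers. Flat bundles have no rational Pontryagin classes. Thus $\ch(\Omega)$ agrees in positive degree with $\ch(Q)+\ch(Q)^\vee$, where $Q$ is the holomorphic cotangent bundle of the moduli space.

The Chern character of $Q$ is given by Mumford's method \cite{Mum}. Let $\pi$ be the universal curve, $\omega$ its relative cotangent bundle, and $D$ the divisor of marked points. Set $K=c_1(\omega(D))$, so that $\kappa_j=\pi_*(K^{j+1})$ and $KD=0$. We have $Q=\pi_*\bigl(\omega^2(D)\bigr)$, with no higher direct image. The Grothendieck-Riemann-Roch formula gives
\begin{align*}
\ch(Q)&=\pi_*\Bigl(\E^{2K-D}\frac{K-D}{\E^{K-D}-1}\Bigr)\\
&=\pi_*\Bigl(\,\sum_{n\geq1}\frac{B_n(2)}{n!}K^n+\sum_{n\geq1}\frac{B_n(1)}{n!}(-D)^n\Bigr),
\end{align*}
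where the $B_n(t)$ are the Bernoulli polynomials. For odd $n\geq3$, we have $B_n(1)=0$ and $B_n(2)=n$. Hence $\ch_j(Q)=\kappa_j/j!$ for even $j\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Apply Theorem~\ref{thm:General} to $B=\W_0^+$, and use the expansion
$$
\log\frac{\E^y-1}{y}=\frac y2+\sum_{j\geq1}\frac{B_{2j}}{2j\,(2j)!}\,y^{2j}.
$$
Together with Lemma~\ref{lem:Tangent}, it gives
$$
2\log\frac{\ch(\K)}{N^m}=\log\frac{\Theta_N}{N^{2m}}=\sum_{j\geq1}\frac{B_{2j}}{2j\,(2j)!}\bigl(1-N^{-2j}\bigr)\,2\kappa_{2j}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:NotFlat}]
An invariant flat connection on $\K$ would induce one on the vector bundle $E$ of \S\ref{subsect:Projective}. Then $\ch(\K)$ would vanish in positive degree on the finite index subgroup. Restriction to a finite index subgroup is injective in rational cohomology, so Theorem~\ref{thm:Main} would force $\kappa_2=0$.

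In degrees at most $(2g-2)/3$, the rational cohomology of the pure mapping class group is freely generated by the $\kappa_j$ and by the Euler classes at the punctures \cite{Bol, Loo, MadWei}. In particular, $\kappa_2\neq0$ when $g\geq7$.
\end{proof}

\section{Invariants of surface diffeomorphisms}
\label{sect:Invariants}

If $\phi$ fixes a weight system, it acts on the corresponding matrix algebra by conjugation by $L_\phi$. The trace of this automorphism is $\Tr L_\phi\cdot\Tr L_\phi^{-1}$. It does not depend on the normalization of $L_\phi$, and it is unchanged when $\phi$ is replaced by its inverse. We compute it by reduction modulo $p$.

\subsection{Periodic diffeomorphisms}

Let $\phi$ have order $n$ prime to $N$. For an $n$--th root of unity $\alpha$, set
$$
f_N(\alpha)=\sum_{k=0}^{N-1}\alpha^{k/N},
$$
where $\alpha^{1/N}=\alpha^{N^*}$. Thus $f_N(1)=N$, and $f_N(\alpha)=(1-\alpha)/(1-\alpha^{1/N})$ otherwise. Let $\overline\Z$ be the ring of algebraic integers.

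\begin{lem}
\label{lem:Lefschetz}
Suppose that $\phi$ preserves $\mu$ and fixes a point $x\in Y_\mu(\overline\Z[1/n])$. Let $\alpha_1$, \dots, $\alpha_{2m}$ be its eigenvalues on the cotangent space at $x$. Then its trace on the fiber of $\A_N^q$ at $x$ is $\prod_if_N(\alpha_i)$.
\end{lem}

\begin{proof}
We show by induction on $N$ that the eigenvalues on the fiber are the products $\prod_i\alpha_i^{k_i/N}$, with $0\leq k_i<N$. This is clear for $N=1$.

Let $N=pM$, and let $\pp$ be a place above $p$. Reduction modulo $\pp$ is injective on $n$--th roots of unity, so we may compute the eigenvalues over $\Fbar$. Choose an automorphism of $\Qbar$ that preserves $\pp$ and induces $a\mapsto a^{1/p}$ on the residue field. It sends $x$ to another fixed point $z\in Y_\mu(\overline\Z[1/n])$, with cotangent eigenvalues $\alpha_i^{1/p}$. Modulo $\pp$, the coordinates of $x$ are the $p$--th powers of those of $z$.

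Over $\Fbar$, the fiber of $\A_N^q$ at $x$ is defined by the relations $(X^{M\gamma}-z^\gamma)^p=0$. It is therefore the restriction of $\A_M^q$ to the subscheme defined by the $p$--th powers of the elements of the maximal ideal $\mm$ of $z$. Filter it by the powers of $\mm$. The associated graded space is the tensor product of $\Sym^{<p}(\mm/\mm^2)$ with the fiber of $\A_M^q$ at $z$, compatibly with $\phi$.

The reduction of $q$ lifts to an $M$--admissible element of $R_\pp$, so the induction hypothesis applies to the second factor. The eigenvalues are then the products $\prod_i\alpha_i^{a_i/p+b_i/N}$, with $0\leq a_i<p$ and $0\leq b_i<M$. It remains to set $k_i=Ma_i+b_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Periodic}]
Realize $\phi$ as an isometry of a cusped hyperbolic metric. It preserves the canonical cell decomposition associated to horocycles of equal length \cite{Pen}. We refine this decomposition equivariantly. In a polygon with non-trivial stabilizer, join the consecutive vertices of one orbit of the stabilizer. Then triangulate the regions with trivial stabilizer.

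The resulting decomposition $\mu$ has two kinds of polygons. There are $t$ free orbits of triangles. For each branch point of order $d\geq3$, there is one orbit of $d$--gons with stabilizer of order $d$. The points with stabilizer of order $2$ lie on edges. Counting triangles and using the Riemann-Hurwitz formula, we find
$$
t+\sum_{i=1}^c\frac{d_i-2}{d_i}=\frac mn=-2\chi(O)+2\sum_{i=1}^c\Bigl(1-\frac1{d_i}\Bigr),
$$
so that $t=c-2\chi(O)$.

Consider a $d$--gon $P$ and a rotation of order $d$ and angle $\theta$. Set $\eta=\E^{\I\theta}$. The only positive configuration that the rotation fixes is the regular polygon. This is a point of $M_{0,d}(\overline\Z[1/n])$, because the differences of distinct $d$--th roots of unity are units in that ring. The tangent space there is the quotient of the $d$ tangent lines at the vertices by $\mathfrak{sl}_2$. Its eigenvalues are the $d$--th roots of unity other than $1$, $\eta$ and $\eta^{-1}$.

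The fiber of $Y(P)\to M_{0,d}$ over this point is a torus of rank $d-1$. The rotation acts on it by a translation composed with a group automorphism, whose eigenvalues are the $d$--th roots of unity other than $1$. Its fixed points thus form a fiber of an isogeny. They are all defined over $\overline\Z[1/n]$, and exactly one is positive.

The fixed set of $\phi$ in $\W^+$ is now described by free choices of weights on one triangle in each free orbit. It is connected, and it contains a point of $Y_\mu(\overline\Z[1/n])$. Every fixed point in $\Tc(S)$ lifts to this set, since an affine map of finite order has a fixed point. The trace of an automorphism of finite order is constant in connected families. We may therefore apply Lemma~\ref{lem:Lefschetz}.

For an orbit of $e$ polygons, the eigenvalues of $\phi$ are the $e$--th roots of the eigenvalues $\beta$ of $\phi^e$ on one polygon. The product of $f_N$ over the $e$--th roots of $\beta$ is $f_N(\beta)$. A free orbit of triangles thus contributes $f_N(1)^2=N^2$. The product of $f_N$ over the non-trivial $d$--th roots of unity is $1$. An orbit of $d$--gons therefore contributes
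$$
\frac1{f_N(\eta)f_N(\eta^{-1})}=\frac{\sin^2(N^*\theta/2)}{\sin^2(\theta/2)}.
$$
This expression is equal to $1$ for a branch point of order $2$, so these points may be included in the product. Finally, the eigenvalues of $L_\phi$ have modulus $1$, and so $\Tr L_\phi\cdot\Tr L_\phi^{-1}=|\Tr L_\phi|^2$.
\end{proof}

\subsection{Pseudo-Anosov diffeomorphisms}

We recall what we need from \cite{BonLiu, Liu}. Let $N$ be odd, and let $\lambda$ be an ideal triangulation of $S$. The kernel $\Lambda_0$ of the form $\sigma$ has rank $s$. It is generated by $(1,\dots,1)$ and by the vectors that count the ends of edges at each puncture. The corresponding central monomials are preserved by the coordinate changes.

Let $x$ be a system of non-zero complex weights on the edges of $\lambda$. A system of \emph{puncture weights} is a character $w$ of $\Lambda_0$ with $w(\delta)^N=x^\delta$. The quotient
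$$
\mathcal B=\T_\lambda^q\big/\bigl(X^{N\gamma}-x^\gamma,\ X^\delta-w(\delta)\text{ for }\delta\in\Lambda_0\bigr)
$$
is then a matrix algebra, of dimension $N^{6g-6+2s}$.

Now let $\phi$ be pseudo-Anosov. The hyperbolic metric of its mapping torus $M_\phi$ gives edge weights $x$ for every ideal triangulation, and these are invariant under $\phi$. They are cross-ratios of cusps, hence algebraic numbers. Since the peripheral holonomy is parabolic, $x^\delta=\pm1$ for $\delta\in\Lambda_0$. Suppose that $w$ is invariant under $\phi$. Then the coordinate changes from $\lambda$ to $\phi(\lambda)$ induce an automorphism of $\mathcal B$. The Bonahon--Liu intertwiner is a matrix $L$ that realizes this automorphism by conjugation.

Let $Z$ be the variety of edge weights $z$ with $z^\delta=x^\delta$ for all $\delta\in\Lambda_0$. It is a translate of a subtorus, and is defined over $\Z$. The diffeomorphism $\phi$ acts birationally on $Z$, and fixes $x$. Let $d\phi$ be its differential at $x$.

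\begin{lem}
\label{lem:Rigid}
The number $\det(\Id-d\phi)$ is non-zero.
\end{lem}

\begin{proof}
A tangent vector fixed by $d\phi$ is a first order deformation of the holonomy of $S$, together with the fixed points at the punctures. Its class in $H^1(S;\mathrm{Ad})$ is invariant under $\phi$, so it extends to a class in $H^1(M_\phi;\mathrm{Ad})$. By definition of $Z$, the derivative of each peripheral element of $\pi_1(S)$ at its fixed point stays equal to $1$. In particular, its trace does not vary.

We use infinitesimal rigidity in the following form: if one non-trivial peripheral element is chosen in each cusp of $M_\phi$, the differentials of their traces define an injection on $H^1(M_\phi;\mathrm{Ad})$ \cite[Appendix~B]{BoiPor}. Our class therefore vanishes, and after conjugation only the fixed points move. Moving the fixed point of $u\mapsto u/(1+u)$ from $0$ to $a\varepsilon$, with $\varepsilon^2=0$, changes the derivative there to $1-2a\varepsilon$. Hence $a=0$, and the tangent vector is zero.
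\end{proof}

\begin{prop}
\label{prop:Congruence}
There is a finite set of primes, depending only on $\phi$, with the following property. If $N$ is a power of a prime $p$ outside this set, then
$$
\bigl(\Tr L\cdot\Tr L^{-1}\bigr)^N\equiv\det(\Id-d\phi)^{N-1}\pmod\pp
$$
for every place $\pp$ above $p$, and for all invariant puncture weights.
\end{prop}

\begin{proof}
Fix a sequence of diagonal exchanges from $\lambda$ to $\phi(\lambda)$. Consider the edge weights that occur along this sequence, and the numbers $1+x_e$ for the exchanged diagonals. Exclude $p=2$, and the primes above which one of these numbers fails to be a unit.

Since $\Lambda_0$ is a direct summand of the lattice of exponents, the presentation of $\mathcal B$ defines a free $R_\pp$--algebra. The only non-monomial factors in the coordinate changes have the form $1+q^jX_e^{\pm1}$, with $j$ odd. They are invertible over $R_\pp$ by \eqref{eq:Product}. So the automorphism of $\mathcal B$ is defined over $R_\pp$.

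Modulo $\pp$ we have $q=1$, and the coordinate changes are the classical ones. Let $z\in Z(\Fbar)$ be the point whose coordinates are the $N$--th roots of those of $x$. It is fixed by $\phi$, and $w(\delta)$ reduces to $z^\delta$. The algebra $\mathcal B$ reduces to the quotient of the coordinate ring of $Z$ by the $N$--th powers of the functions vanishing at $z$.

Let $\nu_i$ be the eigenvalues of $\phi$ on the cotangent space at $z$. Filtering by the powers of the maximal ideal, we see that the trace of the automorphism is
$$
\prod_i\bigl(1+\nu_i+\dots+\nu_i^{N-1}\bigr)=\prod_i(1-\nu_i)^{N-1}.
$$
The action of $\phi$ on $Z$ is defined over $\F_p$, so its eigenvalues at the reduction of $x$ are the $\nu_i^N$. Taking $N$--th powers gives the congruence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:PA}]
By Lemma~\ref{lem:Rigid}, the algebraic number $\det(\Id-d\phi)$ is a unit above all but finitely many primes. Proposition~\ref{prop:Congruence} then shows that $\Tr L\neq0$.
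\end{proof}

\end{document}
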